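\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\ur}{ur}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}\newcommand{\cO}{\mathcal{O}}
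\newcommand{\cA}{\mathcal{A}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\m}{\mathfrak{m}}
\newcommand{\Lalg}{L_{\mathrm{alg}}}

\begin{document}

\title[Theta lifts and the Bloch--Kato conjecture]{Theta Lifts and the Bloch--Kato Conjecture at the Central Point in Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F33, 11F67; Secondary 11F27, 11F46, 11F80}

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_{2n}$ over $\Q$, of symplectic type and square-free conductor, which comes from a definite orthogonal group. Let $p$ be an ordinary prime satisfying explicit conditions. We prove that if a prime $\varpi$ above $p$ divides the normalized central value $\Lalg(\frac12,\pi)$, then the Bloch--Kato Selmer group of $\pi$ is non-zero. More precisely, its length is at least half the valuation of this value. The rank is arbitrary, and nothing is assumed about auxiliary $L$-values of $\pi$. The classes come from congruences satisfied by the theta lift of degree $2n+1$, whose ordinary part we show to be non-zero modulo $\varpi$.
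\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a regular algebraic cuspidal representation of $\GL_{2n}$ over $\Q$ of symplectic type, and let $W$ be the divisible $p$-adic Galois module attached to its central point. According to Bloch and Kato \cite{BK}, a prime dividing the algebraic part of $L(\frac12,\pi)$ should be accounted for by the Selmer group $H^1_f(\Q,W)$. Suppose that $\pi$ has square-free conductor and comes from a definite lattice of rank $2n+1$. For an ordinary prime $p$ satisfying conditions (H1)--(H4) of Section \ref{sec:notation}, we prove
\[
\length H^1_f(\Q,W)\ \geq\ \tfrac12\ord_\varpi \Lalg(\tfrac12,\pi).
\]
Thus $\varpi\mid\Lalg(\frac12,\pi)$ implies $H^1_f(\Q,W)\neq0$, for every $n$. This is Theorem \ref{thm:main}. It applies, for example, to spinor $L$-functions of paramodular forms and to odd symmetric powers of forms of level one.

Constructing Selmer classes from congruences is the method of Ribet \cite{Ri} and Wiles \cite{Wi}. Brown \cite{Br} applied it to Saito--Kurokawa lifts. He obtained the implication above for an elliptic modular form at the point next to the center, provided that certain auxiliary $L$-values are less divisible by $\varpi$. Yoshida lifts are used similarly in \cite{AK,BDS}, and other theta lifts in \cite{Zh}. At the central point the case $n=1$ is well understood, and much stronger results follow from the main conjecture \cite{SU3}. In higher rank, Selmer classes in characteristic zero have been constructed from the \emph{vanishing} of the central value by Bella\"iche and Chenevier \cite{BC} and by Skinner and Urban \cite{SU2}; see \cite{Mu} for recent progress. Work such as \cite{Sw} bounds Selmer groups from above. We know of no earlier result for $n\geq2$ that deduces a central Selmer class from \emph{divisibility} of the central value without auxiliary non-vanishing hypotheses. The usual obstacle is to show that the lift in question is non-zero modulo $\varpi$. This is already delicate for Yoshida lifts \cite{HN}, and in higher rank it leads to $L$-values about which nothing is known.

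We avoid the obstacle by using the whole Rallis tower. Let $\Theta^g$ be the theta lift of degree $g$, a Siegel modular form of half-integral weight. The normalized central value is the square of the content of $\Theta^n$. The analogue of the Saito--Kurokawa lift is $\Theta^{n+1}$, but we pass to $\Theta^{2n+1}$. In that degree the values of the original form on the orthogonal group are themselves Fourier coefficients, and a computation in two spherical Hecke algebras shows that the ordinary part is non-zero modulo $\varpi$ (Proposition \ref{prop:nonzero}).

The price is that the Galois representation of $\Theta^{2n+1}$ is
\[
\rho\oplus\varepsilon^{-n}\oplus\dots\oplus1\oplus\dots\oplus\varepsilon^{n+1},
\]
where $\rho$ belongs to $\pi$ and $\varepsilon$ is the cyclotomic character. A congruence could therefore be explained by any of several twists of $\rho$. We single out the central twist as follows. In the ordinary filtration at $p$, the trivial character comes before all the other powers of $\varepsilon$. So every extension of it by another power splits at $p$, and then splits globally. On the other hand, divisibility of $\Theta^n$ gives a congruence with forms whose Galois representations have no summand lifting the trivial character. What remains is an extension of $1$ by $\rho$.

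For the two characters of a Saito--Kurokawa lift, this use of the ordering at $p$ is due to Skinner and Urban \cite{SU1}, in characteristic zero. The linear algebra of Section \ref{sec:galois} is that of \cite{BC}. Our Galois representations come from Arthur's classification \cite{Ar} by way of Gan and Ichino \cite{GI}, and our theorem depends on that classification.

We do not prove the full formula of Bloch and Kato. One expects the inequality to be an equality once the factor $\frac12$ is removed. Also, the period in $\Lalg$ is a ratio of Petersson norms of $p$-primitive forms, as is customary in the doubling method, and we do not compare it with a motivic period.

\section{Notation and definitions}\label{sec:notation}

Fix $n\geq1$, put $m=2n+1$, and let $N\geq1$ be square-free. Fix a prime $p$ and an isomorphism $\overline{\Q}_p\cong\C$. Let $K/\Q_p$ be a finite extension with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $K$ when convenient; this multiplies both sides of our inequality by the same number. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$ and reduction $\omega$. Frobenius elements are arithmetic, $D_p$ is a decomposition group, and $\ur(a)$ is the unramified character of $D_p$ sending Frobenius to $a$.

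Fix a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$, put $\lambda_i=0$ for $i>n$, and set
\[
h_i=\lambda_i+n+1-i\qquad(1\leq i\leq m).
\]
Thus $h_{n+1},\dots,h_m$ are $0,-1,\dots,-n$. For a lattice $\Lambda$, let $S(\Lambda)$ be the module of $\cO$-valued $|\lambda|$-linear forms on $\Lambda$ that lie, over $K$, in the image of the Young symmetrizer of $\lambda$. If $\Lambda'$ has elementary divisors $p^{\mu_i}$ relative to $\Lambda$, with $\mu_1\geq\mu_2\geq\cdots$, then
\begin{equation}\label{eq:schur}
p^{\langle\lambda,\mu\rangle}S(\Lambda')\subset S(\Lambda),\qquad \langle\lambda,\mu\rangle=\textstyle\sum\lambda_i\mu_i.
\end{equation}

\subsection{Forms on the orthogonal group}
Let $L$ be a positive definite even lattice of rank $m$ and determinant $2N$. Put $Q(x)=(x,x)/2$, $V=L\otimes\Q$ and $A=L^*/L$. At each prime, $L$ is the sum of an even unimodular lattice of rank $2n$ and a lattice of rank one. Hence $A$ is cyclic and $Q:A\to\Q/\Z$ is anisotropic.

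A \emph{marked lattice} is a lattice $L'\subset V$ in the genus of $L$ with an isometry $\iota:L'^*/L'\to A$. A form of weight $\lambda$ is an $\Or(V)$-equivariant function $\phi$ from marked lattices to the traceless tensors in $S(L)\otimes\C$. We fix such a form $\phi$ that generates an irreducible automorphic representation and has real algebraic coefficients. We scale it so that $\phi(L')\in S(L')$ for all $L'$ and $\phi(L_0)\notin\varpi S(L_0)$ for some $L_0$.

We assume that at all $\ell\nmid N$ the Satake parameters of $\phi$ are those of a cuspidal representation $\pi$ of $\GL_{2n}$ of symplectic type, with conductor $N$ and infinitesimal character $\{\pm(h_i-\frac12):i\leq n\}$. We then say that $\pi$ \emph{comes from} $\phi$.

\begin{remark}\label{rem:exist}
By the multiplicity formula \cite{Ta,Is}, every such $\pi$ with root number $+1$ comes from some $\phi$ if $N>1$, or if $N=1$ and $n\equiv0,3\pmod4$. We use this only in Section \ref{sec:examples}.
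\end{remark}

Let $\rho\cong\rho^\vee(1)$ be the $2n$-dimensional Galois representation of $\pi$, let $T$ be a stable lattice, and put $W=T\otimes K/\cO$. If $\beta_{\ell,i}^{\pm1}$ are the Satake parameters at $\ell\nmid Np$, then $\rho(\Frob_\ell)$ has eigenvalues $\ell^{1/2}\beta_{\ell,i}^{\pm1}$. We call $\pi$ \emph{ordinary} at $p\nmid N$ if its parameters can be arranged so that
\[
\alpha_i=p^{h_i-1/2}\beta_{p,i}\in\cO^\times\qquad(1\leq i\leq n).
\]
Then $T$ has a saturated $D_p$-submodule $T^+$ with constituents $\psi_i=\varepsilon^{h_i}\ur(\alpha_i^{-1})$, $1\leq i\leq n$, and $T/T^+$ has constituents $\varepsilon\psi_i^{-1}$ (see Lemma \ref{lem:ord}). The following hypotheses are in force from now on.
\begin{enumerate}
\item[(H1)] $p\nmid\#\Sp_{2m}(\Z/2N\Z)$.
\item[(H2)] For $-n\leq j\leq n+1$, the $\omega^j$-part of the $p$-class group of $\Q(\mu_p)$ is zero.
\item[(H3)] $\overline\rho$ is absolutely irreducible, and is ramified at every prime dividing $N$.
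\item[(H4)] $\pi$ is ordinary at $p$. No $\overline\psi_i$ equals any $\omega\overline\psi_k^{-1}$, or any $\omega^j$ with $-n\leq j\leq n+1$. If $\lambda_n=0$, then $\alpha_n\not\equiv-1\pmod\varpi$.
\end{enumerate}

By (H1), $p\nmid2N$ and $4$ has order greater than $m$ modulo $p$, so $p>2m+1$. Condition (H2) does not involve $\pi$. By Herbrand's theorem and reflection \cite[Theorems 6.17 and 10.9]{Wa}, it holds if $p$ does not divide the numerator of $B_i$ for even $2\leq i\leq n+1$, nor that of $B_{p-i}$ for odd $3\leq i\leq n+1$. The last two requirements of (H4) hold if $\alpha_i\alpha_k\not\equiv1\pmod\varpi$ for all $i,k$.

\subsection{Siegel modular forms}
For $n\leq g\leq m$ and even $w\geq0$, let $M^g_w$ be the space of holomorphic Siegel modular forms of degree $g$ for $\Mp_{2g}(\Z)$, of weight $(\lambda_i+\frac m2+w)_{i\leq g}$, with values in the Weil representation $\C[A^g]$. We write the Fourier coefficients of $F\in M^g_w$ as
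\[
a_F(\Lambda,q,\xi)\in S(\Lambda)\otimes\C.
\]
Here $\Lambda\cong\Z^g$, $\xi:\Lambda\to A$ is a homomorphism, and $q$ is a positive semi-definite quadratic form with $q\equiv Q\circ\xi\pmod\Z$. The coefficients are compatible with isomorphisms of triples. Let $M^g_w(\cO)$ consist of the forms with all coefficients in $S(\Lambda)$. For $K$ large it is a lattice spanning $M^g_w$ \cite{Sh}. Congruences between forms are congruences between all Fourier coefficients.

For $g>n$, the Siegel operator $\Phi:M^g_w\to M^{g-1}_w$ is given by
\[
a_{\Phi F}(\Lambda,q,\xi)=a_F(\Lambda\oplus\Z,\,q\oplus0,\,\xi\oplus0).
\]
The right side lies in $S(\Lambda)\otimes\C$ because it is fixed by the unipotent automorphisms of the triple. Since $A$ is anisotropic, every triple with $q$ singular has this shape. So $\Phi F$ records all singular coefficients of $F$, and $\ker\Phi$ is the space of cusp forms.

For $\ell\nmid2N$, we split the metaplectic extension by $\C^\times$ over $\Sp_{2g}(\Z_\ell)$ and over the Siegel parabolic by means of the Weil representation of $V$. The first group fixes the characteristic function of $L_\ell^g$, and $a\in\GL_g$ acts by $\varphi(x)\mapsto|\det a|^{m/2}\varphi(xa)$. The Satake isomorphism then identifies the spherical Hecke algebra with the Weyl-invariant polynomials in $\beta_1^{\pm1},\dots,\beta_g^{\pm1}$. Let $t_\ell$ correspond to $\ell^{1/2}\sum(\beta_i+\beta_i^{-1})$. We use two standard facts (see \cite{AZ}).

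First, $\Phi$ is Hecke equivariant for the specialization
\begin{equation}\label{eq:zhark}
\beta_g\mapsto\ell^{\,w+h_g-1/2}.
\end{equation}
Second, choose coset representatives $\left(\begin{smallmatrix}{}^tD^{-1}&B\\0&D\end{smallmatrix}\right)$ and group them by $\det D=\ell^j$. A Hecke operator $t$ at $\ell$ then acts on $M^g_w$ as a finite sum
\begin{equation}\label{eq:weight}
t=\sum_j\ell^{-jw}t^{(j)},
\end{equation}
where the $t^{(j)}$ are operators on formal Fourier series that do not depend on $w$. They have bounded denominators, and they preserve $p$-integrality if $t=t_\ell$ with $\ell\neq p$.

\section{The theta correspondence}

The theta lift $\Theta^g\in M^g_0$ of $\phi$ is defined by
\begin{equation}\label{eq:theta}
a_{\Theta^g}(\Lambda,q,\xi)=\sum_{(L',\iota)}\frac1{\#\Aut(L',\iota)}\sum_x x^*\phi(L').
\end{equation}
The outer sum is over isomorphism classes of marked lattices. The inner sum is over the maps $x:\Lambda\to L'^*$ with $Q\circ x=q$ and $\iota\circ x=\xi$. This is a sum of theta series with pluriharmonic coefficients. The automorphism groups have order prime to $p$ since $p>m+1$, so $\Theta^g\in M^g_0(\cO)$. Since $V$ is definite, $\Phi\Theta^g=\Theta^{g-1}$.

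\begin{theorem}[\cite{Ra}, {\cite[Chapter 5]{MVW}}]\label{thm:eichler}
For $\ell\nmid2Np$ we have $t_\ell\Theta^m=a_\ell\Theta^m$, where
\[
a_\ell=\Tr\rho(\Frob_\ell)+\sum_{j=-n}^{n+1}\ell^j.
\]
\end{theorem}

No Satake parameter of $\pi$ has absolute value $\ell^{1/2}$. Hence the lifts of degree less than $n$ vanish and $\Theta^n$ is cuspidal. Its norm is given by the Rallis inner product formula.

\begin{theorem}[\cite{GQT,Ya}]\label{thm:rallis}
We have
\[
\langle\Theta^n,\Theta^n\rangle=c\,L(\tfrac12,\pi)\,\langle\phi,\phi\rangle,
\]
where $c$ is the product of the normalized local doubling integrals at the places dividing $2N\infty$ and of a constant fixed by the Haar measures.
\end{theorem}

The number $c$ is purely local. If $N=1$ it depends only on $n$ and $\lambda$, because the characteristic function of a coset of $L_2^n$ in its dual has normalized matrix coefficient $h\mapsto[L_2:L_2\cap hL_2]^{-n}$, just as at an odd prime.

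\begin{definition}\label{def:alg}
If $\Theta^n\neq0$, let $G$ be a real algebraic multiple of $\Theta^n$ that lies in $M^n_0(\cO)$ and is non-zero modulo $\varpi$. This is the $p$-primitive Shimura--Waldspurger correspondent of $\phi$. Put
\[
\Lalg(\tfrac12,\pi)=c\,\frac{L(\frac12,\pi)\,\langle\phi,\phi\rangle}{\langle G,G\rangle}.
\]
If $\Theta^n=0$, that is, if $c\,L(\frac12,\pi)=0$, put $\Lalg(\frac12,\pi)=0$.
\end{definition}

By Theorem \ref{thm:rallis},
\begin{equation}\label{eq:content}
\ord_\varpi\Lalg(\tfrac12,\pi)=2\sup\{e:\Theta^n\equiv0\pmod{\varpi^e}\}.
\end{equation}
The rest of the proof uses the $L$-value only through \eqref{eq:content}.

\section{Extending forms from the boundary}

Since $p\geq m+3$, there is a scalar form $E$ of level one, degree $m$ and weight $p-1$ with $E\equiv1\pmod p$ \cite{BN}. We also write $E$ for its images under $\Phi$.

\begin{lemma}\label{lem:lift}
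Let $n<g\leq m$ and $F\in M^g_w(\cO)$, and suppose $\Phi F\equiv0\pmod\varpi$. For all large $s$ there is a cusp form $C\in M^g_{w+s(p-1)}(\cO)$ with $C\equiv F\pmod\varpi$.
\end{lemma}

\begin{proof}
Let $X$ be a smooth projective toroidal compactification over $\cO$ of the Siegel variety of principal level $8N$. Let $D$ be its boundary and $X^*$ the minimal compactification \cite{FC}. For $b\in\{0,1\}^g$ put
\[
\theta_b(Z)=\sum_{x\in\Z^g+b/2}e^{2\pi i\,{}^txZx}.
\]
These are the values at the origin of a basis of sections of twice the principal polarization, in any characteristic other than $2$ \cite{Mum}. That linear system has no base points. On each boundary stratum, the $\theta_b$ restrict to functions spanning the theta constants of lower degree. So the weight one forms $\theta_b^2$ have no common zero on $X^*$. As the Hodge line bundle is ample on $X^*$, for some $s'$ there are integral forms $G_b$ with
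\[
E^{s'}=\sum_b\theta_b^2G_b.
\]

Let $F_\xi$ be the components of $F$. Each $F_\xi\theta_b$ has integral weight and level $8N$, so it is a section of an automorphic bundle $\mathcal V$ on $X$. The $\cO$-span of these sections is stable under $\Sp_{2g}(\Z)$. Hence their singular Fourier coefficients vanish modulo $\varpi$ at every cusp, and their reductions are sections of $\mathcal V(-D)$.

The higher direct images of $\mathcal V(-D)$ on $X^*$ vanish (\cite{LS}, \cite[\S3.3.2]{Bo}). So $H^1(X,\mathcal V(-D))$ vanishes after twisting by a large power of the Hodge line bundle. For large $s''$ there are therefore integral cusp forms $H_{\xi,b}\equiv E^{s''}F_\xi\theta_b\pmod\varpi$. The cusp forms
\[
C'_\xi=\sum_bH_{\xi,b}\,\theta_b\,G_b
\]
are congruent to $E^{s'+s''}F_\xi$ at every cusp. The group $\Mp_{2g}(\Z)$ acts on tuples of such forms through a finite quotient, whose order is prime to $p$ by (H1). The average of $(C'_\xi)$ over this quotient is the required form.
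\end{proof}

The next argument is used for scalar forms of level one in \cite{GM}.

\begin{proposition}\label{prop:extend}
Let $n\leq g\leq m$ and $H\in M^g_w(\cO)\cap\Phi^{m-g}(M^m_w)$. Then $E^sH\in\Phi^{m-g}(M^m_{w+s(p-1)}(\cO))$ for all large $s$.
\end{proposition}

\begin{proof}
Call a form \emph{extendable} if it is the image under a power of $\Phi$ of a form of degree $m$, not necessarily integral. Cusp forms of large weight are extendable, by their convergent Klingen Eisenstein series \cite[\S5]{Kl}. (One places a cusp form of degree $g'$ in the components indexed by $A^{g'}\times\{0\}$ and averages over cosets of the Klingen parabolic.)

We use descending induction on $g$; the case $g=m$ is trivial. Write $H=\Phi F$ with $F$ extendable and $\varpi^aF$ integral. If $a\geq1$, Lemma \ref{lem:lift} gives a cusp form $C\equiv E^s\varpi^aF\pmod\varpi$ of large weight. Then $F'=E^sF-\varpi^{-a}C$ is extendable, $\varpi^{a-1}F'$ is integral, and $\Phi F'=E^sH$. After $a$ such steps we have an integral extendable form of degree $g+1$ whose image is $H$ times a power of $E$. Apply the induction hypothesis to it.
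\end{proof}

\section{Hecke operators at $p$}

We now work in degree $m$. For $1\leq i\leq n+1$, define an operator on formal Fourier series by
\[
a_{\cU_iF}(\Lambda,q,\xi)=p^{\lambda_1+\dots+\lambda_i}\sum_{\Lambda/\Lambda'\cong(\Z/p)^i}a_F(\Lambda',q|_{\Lambda'},\xi|_{\Lambda'}).
\]
These operators commute, and they preserve integrality by \eqref{eq:schur}. Let $\sigma_i$ be the $i$-th elementary symmetric function of $\beta_1^{\pm1},\dots,\beta_m^{\pm1}$, viewed in the spherical Hecke algebra at $p$. On $M^m_w$ put
\[
\cT_i=p^{\sum_{r\leq i}(w+h_r-1/2)}\,\sigma_i.
\]

\begin{lemma}\label{lem:TU}
For large $w$ we have $\cT_iF\equiv\cU_iF\pmod\varpi$ for all $F\in M^m_w(\cO)$.
\end{lemma}

\begin{proof}
The double coset of $\diag(p^{-1}1_i,1_{m-i},p1_i,1_{m-i})$ has Satake transform $p^{im-i(i-1)/2}\sigma_i$ plus a combination of the $\sigma_j$ with $j<i$. Its cosets have $\det D=p^j$ with $j\leq i$. Those with $j=i$ have $D$ integral with cokernel $(\Z/p)^i$, and there are $p^{i(m+1)}$ choices of $B$ for each $D$. They contribute $p^{i(m+1)-i(m/2+w)}$ times the sum over sublattices $\Lambda'$ above.

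Since $w+h_r-\frac12=\lambda_r+\frac m2+w-r$, these powers of $p$ combine with the normalization of $\cT_i$ to give $p^{\lambda_1+\dots+\lambda_i}$. So by \eqref{eq:weight}, $\cT_i-\cU_i$ is a sum of operators independent of $w$, multiplied by positive powers of $p^w$.
\end{proof}

Put $u_i=\alpha_1\cdots\alpha_i$ for $i\leq n$, and $u_{n+1}=u_n$. The following is the non-vanishing statement on which the method rests.

\begin{proposition}\label{prop:nonzero}
Let $f\in\cO[X_1,\dots,X_{n+1}]$ satisfy $f(u_1,\dots,u_{n+1})\in\cO^\times$. Then $f(\cU_1,\dots,\cU_{n+1})\Theta^m\not\equiv0\pmod\varpi$.
\end{proposition}

\begin{proof}
Let $\cU^a=\prod\cU_i^{a_i}$ be a monomial with $a_n\geq1$. We show that the coefficient of $\cU^a\Theta^m$ at the triple $(L_0^*,Q,\iota)$ is congruent modulo $\varpi$ to
\begin{equation}\label{eq:coef}
\Big(\prod u_i^{a_i}\Big)\,(1+p^{\lambda_n}\alpha_n^{-1})\,\phi(L_0).
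\end{equation}
The middle factor is a unit by (H4). So \eqref{eq:coef} gives $\cU_nf(\cU)\Theta^m\not\equiv0$, which suffices.

We need two facts about the spherical Hecke algebra of a split group over $\Q_p$ \cite[\S\S3--4]{Gr}. Let $\delta$ be half the sum of the positive roots. For a dominant coweight $\mu$, let $[\mu]$ be its double coset and $\chi_\mu$ the character of highest weight $\mu$ of the dual group. Let $C_\mu$ have Satake transform $p^{\langle\delta,\mu\rangle}\chi_\mu$. Then
\begin{equation}\label{eq:KL}
C_\mu\in\sum_{\nu\leq\mu}(1+p\Z)[\nu],\qquad C_\mu C_{\mu'}\in C_{\mu+\mu'}+\sum_{\nu<\mu+\mu'}p\Z\,C_\nu.
\end{equation}
The first holds because Kazhdan--Lusztig polynomials have constant term $1$. The second follows by decomposing $\chi_\mu\chi_{\mu'}$.

\emph{Step 1: the coefficient as a sum over neighbors.} Let $\Lambda'\subset L_0^*$ have $p$-power index. Since $\Lambda'$ has rank $m$, every $x$ in \eqref{eq:theta} extends to an isometry of $V$. So the coefficient of $\Theta^m$ at $\Lambda'$ is $\sum\phi(L')$, summed over the marked lattices that agree with $L_0$ away from $p$ and contain $\Lambda'$ at $p$.

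Such an $L'$ has a type $\nu$, a partition with at most $n$ parts, defined by $L_0/(L_0\cap L')\cong\bigoplus\Z/p^{\nu_i}$. The lattices of type $\nu$ make up the Hecke operator $[\nu]$ of $\SO(V_p)$. Let $b_\nu$ be its eigenvalue on $\phi$. By \eqref{eq:schur} and the choice of $L_0$, we have $p^{\langle\lambda,\nu\rangle}b_\nu\in\cO$. Put $\mu_i=a_i+\dots+a_{n+1}$. The coefficient we want is
\begin{equation}\label{eq:sum}
p^{\langle\lambda,\mu\rangle}\sum_\nu N(\nu)\,b_\nu\cdot\phi(L_0),
\end{equation}
where $N(\nu)$ counts the chains of sublattices, with steps prescribed by $\cU^a$, that end inside a given sublattice of type $\nu$.

\emph{Step 2: a computation for $\GL_m$.} Put $d=|\mu|-|\nu|$; if $d<0$ then $N(\nu)=0$. The sum over sublattices with quotient $(\Z/p)^i$ is $C_{(1^i,0^{m-i})}$, and the sum over all overlattices of index $p^d$ is $C_{(0,\dots,0,-d)}$. Thus $N(\nu)$ is the coefficient of $[\nu]$ in
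\[
C_{(0,\dots,0,-d)}\prod_iC_{(1^i,0^{m-i})}^{\,a_i}.
\]
Since $\nu$ has at most $n$ parts, \eqref{eq:KL} gives $N(\nu)\equiv1\pmod p$ if
\begin{equation}\label{eq:dom}
\nu_1+\dots+\nu_r\leq\mu_1+\dots+\mu_r\qquad(1\leq r\leq n),
\end{equation}
and $N(\nu)=0$ otherwise.

\emph{Step 3: a computation for $\SO_m$.} Put $\mu'=(\mu_1,\dots,\mu_n)$ and $\mu''=(\mu_1,\dots,\mu_{n-1},\mu_n-1)$. In the dominance order for the dual group $\Sp_{2n}$, condition \eqref{eq:dom} says $\nu\leq\mu'$ when $|\mu'|-|\nu|$ is even, and $\nu\leq\mu''$ when it is odd. It also implies $\langle\lambda,\nu\rangle\leq\langle\lambda,\mu\rangle$, so each $p^{\langle\lambda,\mu\rangle}b_\nu$ that occurs is integral. By \eqref{eq:KL}, the scalar in \eqref{eq:sum} is congruent to the eigenvalue on $\phi$ of
\[
p^{\langle\lambda,\mu'\rangle}C_{\mu'}+p^{\lambda_n}\cdot p^{\langle\lambda,\mu''\rangle}C_{\mu''}.
\]
Now $\lambda+\delta=(h_i-\frac12)_i$ is strictly dominant and $\beta_{p,i}=p^{-(h_i-1/2)}\alpha_i$. So for dominant $\eta$, only the highest weight survives modulo $\varpi$ in $p^{\langle\lambda+\delta,\eta\rangle}\chi_\eta(\beta_p)$, and it contributes $\prod\alpha_i^{\eta_i}$. As $\prod_{i\leq n}\alpha_i^{\mu_i}=\prod u_i^{a_i}$, this gives \eqref{eq:coef}.
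\end{proof}

\section{The congruence}

Let $\cN_w$ be the kernel of $\Phi^{m-n}$ on $M^m_w(\cO)$. For $w$ and $K$ large it is stable under the $t_\ell$ with $\ell\nmid2Np$ and under $\cT_1,\dots,\cT_{n+1}$. Let $\widetilde\T$ be the $\cO$-algebra these operators generate on $\cN_w$, and put
\[
\m=(\varpi,\ t_\ell-a_\ell,\ \cT_i-u_i)\subset\widetilde\T.
\]
Let $\T$ be the $\cO$-algebra generated by the $t_\ell$ alone on the localization $\cN_{w,\m}$.

\begin{theorem}\label{thm:cong}
Suppose $\Theta^n\equiv0\pmod{\varpi^e}$ with $e\geq1$. There are arbitrarily large $w\equiv0\pmod{p-1}$ for which $\m$ is a maximal ideal and there is an $\cO$-algebra homomorphism
\[
\T\to\cO/\varpi^e,\qquad t_\ell\mapsto a_\ell.
\]
\end{theorem}

\begin{proof}
The form $\varpi^{-e}\Theta^n$ is integral and equals $\Phi^{m-n}(\varpi^{-e}\Theta^m)$. Let $s$ be a large multiple of $p^e$, and put $w=s(p-1)$. By Proposition \ref{prop:extend} there is $H\in M^m_w(\cO)$ with $\Phi^{m-n}H=\varpi^{-e}E^s\Theta^n$. Then
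\[
F=E^s\Theta^m-\varpi^eH
\]
lies in $\cN_w$, and $F\equiv\Theta^m\pmod{\varpi^e}$. Since $\ell^w\equiv1\pmod{p^e}$, equation \eqref{eq:weight} and Theorem \ref{thm:eichler} give $t_\ell F\equiv a_\ell F\pmod{\varpi^e}$.

By Lemma \ref{lem:TU} and Proposition \ref{prop:nonzero}, no element of $1+\m$ kills $F$ modulo $\varpi$. So $\m$ is a proper ideal, and the component $F_\m$ of $F$ in $\cN_{w,\m}$ is non-zero modulo $\varpi$. The action of $\T$ on $F_\m$ modulo $\varpi^e$ gives the homomorphism.
\end{proof}

\section{Galois representations and Selmer groups}

\subsection{Cusp forms of half-integral weight}
For $b\in\Z_\ell$ with $\ord_\ell b=\ord_\ell2N$, let $L^{(r)}$ be the sum of the lattice $\langle b\rangle$ and $r$ hyperbolic planes. Let $J_r=\SO(L^{(r)})$, a compact open subgroup of the split group $\SO_{2r+1}(\Q_\ell)$. Let $K_r\subset J_r$ be the kernel of the action on the discriminant group. If $\ell\nmid N$, then $K_r$ is hyperspecial. If $\ell\mid N$, it is the paramodular group of level $\ell$, a parahoric subgroup of index two in $J_r$.

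\begin{lemma}\label{lem:para}
Let $\ell\mid N$, and let $\Pi$ be an irreducible representation of $\SO_{2r+1}(\Q_\ell)$ with $\Pi^{K_r}\neq0$. Then the Langlands parameter of $\Pi$ is trivial on inertia, and its monodromy operator has rank at most one.
\end{lemma}

\begin{proof}
The group is the product of a Borel subgroup and $J_r$, and $K_r$ is normal in $J_r$. So an induced representation $\Delta_1\times\dots\times\Delta_t\rtimes\tau$, with $\tau$ on $\SO_{2k+1}$, has $K_r$-fixed vectors only if all $\Delta_i$ are spherical and $\tau^{K_k}\neq0$.

By the Langlands classification, $\Pi$ is a subquotient of such a representation with the $\Delta_i$ essentially square-integrable and $\tau$ square-integrable, and its parameter is the corresponding sum. Hence the $\Delta_i$ are unramified characters and $\tau^{K_k}\neq0$. In particular $\tau$ has Iwahori-fixed vectors.

By the classification of discrete series \cite{MT}, there are two possibilities for such a $\tau$. Either it embeds in an induced representation with a twisted Steinberg factor of some $\GL_a$, $a\geq2$, or its parameter is a sum of distinct terms $\eta\boxtimes S_2$. Here $\eta$ is unramified with $\eta^2=1$, and $S_d$ is the $d$-dimensional representation of $\mathrm{SL}_2$. The first case is excluded by the first paragraph. In the second case $k\leq2$. If $k=2$, then $\tau$ is of type Va and has paramodular level $\ell^2$ \cite[Table A.12]{RS}. So $k\leq1$.
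\end{proof}

\begin{proposition}\label{prop:galois}
Let $w>2m$ and let $C\in M^g_w$ be a cuspidal eigenform, with Satake parameters $\gamma_{\ell,i}^{\pm1}$. There is a semisimple $p$-adic representation $R_C$ of $G_\Q$, of dimension $2g$, with the following properties.
\begin{enumerate}
\item It is unramified outside $Np$. For $\ell\nmid2Np$ the eigenvalues of $\Frob_\ell$ are $\ell^{1/2}\gamma_{\ell,i}^{\pm1}$.
\item It is crystalline at $p$, with Hodge--Tate weights $w+h_i$ and $1-w-h_i$ for $i\leq g$. The crystalline Frobenius has eigenvalues $p^{-1/2}\gamma_{p,i}^{\pm1}$.
\item For $\ell\mid N$ and $y$ in the inertia group at $\ell$, $R_C(y)-1$ is nilpotent of rank at most one.
\item It has no constituent of dimension one.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma$ be an irreducible summand of the cuspidal representation of $\Mp_{2g}$ generated by the components of $C$. We use two results.

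(a) Let $V'$ be a split quadratic space of dimension $2r+1$, with $r>2g+1$. The tensor product $\Pi$ of the local theta lifts of $\sigma$ is a discrete automorphic representation of $\SO(V')$, with Arthur parameter $\Psi\oplus S_{2r-2g}$. Changing $V'$ twists $\Psi$ by the quadratic character of the ratio of the discriminants \cite[Remark 1.3, Theorem 2.1, Proposition 3.1]{GI}.

(b) Each $\Pi_\ell$ lies in the local packet of this Arthur parameter \cite[Theorem 1.5.2]{Ar}. The Weil--Deligne representation attached to the Arthur parameter therefore has the same semisimple part as that of $\Pi_\ell$, and its monodromy lies in the closure of the orbit of the monodromy of $\Pi_\ell$ \cite[Theorem 1.3]{HLLZ}.

Define $\Psi=\bigoplus\tau_k\boxtimes S_{d_k}$ by taking $V'$ with the discriminant of $V$. For $\ell\nmid2N$, the unramified theta correspondence and (b) show that $\Psi$ is unramified with parameters $\gamma_{\ell,i}^{\pm1}$. Its infinitesimal character is that of $\sigma$ \cite{Pr}, namely $\{\pm(w+h_i-\frac12)\}$, which is regular. So each $\tau_k$ is self-dual and regular algebraic up to twist. It has a Galois representation satisfying local-global compatibility (\cite[Theorem 2.1.1]{BGGT}, \cite{Ca}). Let $R_C$ be the sum of the Tate twists of these representations prescribed by $\Psi$. This gives (2), and (1) away from $2$.

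Let $\ell\mid2N$. Write $L_\ell$ as the sum of an even unimodular lattice and $\langle b\rangle$, with $b\in\Z$. Take for $V'$ the sum of $\langle b\rangle$ and $r$ hyperbolic planes. The resulting twist of $\Psi$ is by a character unramified at $\ell$. We claim that $\Pi_\ell^{K_r}\neq0$ for large $r$.

The Weil representation $\Omega$ of $\langle b\rangle$ contains the functions on $A_\ell^g$. By the transformation law of $C$, this space has an irreducible $\Mp_{2g}(\Z_\ell)$-submodule in common with $\sigma_\ell$. Let $\varphi$ and $v$ be corresponding non-zero vectors. The tensor product of $\varphi$ with the characteristic functions of the hyperbolic lattices is fixed by $K_r$. In the stable range, $\Pi_\ell$ is obtained from the Weil representation tensored with $\overline\sigma_\ell$ by dividing by the radical of the form given by integrating matrix coefficients \cite{Li}. On our vector this form has the value
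\[
\int_{\Sp_{2g}(\Q_\ell)}\langle\Omega(y)\varphi,\varphi\rangle\,\overline{\langle\sigma_\ell(y)v,v\rangle}\;\kappa(y)^r\,dy,
\]
where $\kappa$ is the spherical matrix coefficient for one hyperbolic plane. We have $\kappa=1$ on $\Sp_{2g}(\Z_\ell)$ and $0<\kappa\leq1/\ell$ elsewhere. As $r\to\infty$, the integral tends to the integral over $\Sp_{2g}(\Z_\ell)$, which is positive. This proves the claim. Now (b) and Lemma \ref{lem:para} give (3). If $N$ is odd, (b) also gives (1) at $2$.

A one-dimensional constituent would be $\varepsilon^h$ times a character of finite order, with $|h-\frac12|\geq w-n-\frac12>g$. This is impossible, since unitarity of $\sigma_\ell$ gives $|\gamma_{\ell,i}^{\pm1}|\leq\ell^g$.
\end{proof}

\begin{lemma}\label{lem:ord}
Let $R$ be a crystalline representation of $D_p$ with Hodge--Tate weights $k_1>k_2>\cdots$. Let $y_i$ be $p^{k_1+\dots+k_i}$ times the $i$-th elementary symmetric function of its Frobenius eigenvalues, with $y_0=1$. Suppose $y_1,\dots,y_s$ are units. Then $R$ has a subrepresentation with constituents $\varepsilon^{k_i}\ur(z_i^{-1})$, $1\leq i\leq s$, where $z_i\equiv y_i/y_{i-1}\pmod\varpi$.
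\end{lemma}

\begin{proof}
Order the eigenvalues $x_1,x_2,\dots$ by increasing valuation. Weak admissibility gives $\ord_p(x_1\cdots x_i)\geq-(k_1+\dots+k_i)$ for all $i$, and the hypothesis forces equality for $i\leq s$. So $\ord_px_i=-k_i$ for $i\leq s$, and the other eigenvalues have larger valuation. The span of the first $i$ eigenlines is then weakly admissible for each $i\leq s$. Take $z_i=p^{k_i}x_i$.
\end{proof}

\subsection{Selmer groups}
The group $H^1_f(\Q,W)$ consists of the classes that lie, at each prime $\ell$, in the image of $H^1_f(\Q_\ell,T\otimes K)$ \cite{BK}. Put $W^+=T^+\otimes K/\cO$.

\begin{lemma}\label{lem:selmer}
The map $H^1(\Q,W[\varpi^e])\to H^1(\Q,W)$ is injective. A class maps into $H^1_f(\Q,W)$ if it is unramified at all $\ell\neq p$ and comes from $H^1(\Q_p,W^+[\varpi^e])$ at $p$.
\end{lemma}

\begin{proof}
Injectivity follows from $H^0(\Q,W)=0$. For $\ell\mid N$, a generator $y$ of tame inertia has $\rho(y)-1$ of rank one and non-zero modulo $\varpi$, by (H3). So the inertia invariants of $W$ are divisible for every $\ell\neq p$, and unramified classes satisfy the local condition.

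At $p$, (H4) shows that $\omega$ is not a constituent of $T^+/\varpi$. Hence $H^2(\Q_p,T^+)=0$, and $H^1(\Q_p,T^+\otimes K)$ surjects onto $H^1(\Q_p,W^+)$. Since also the Hodge--Tate weights of $T^+$ are positive, the dimension formula \cite[Corollary 3.8.4]{BK} gives $H^1(\Q_p,T^+\otimes K)=H^1_f(\Q_p,T^+\otimes K)$.
\end{proof}

\begin{lemma}\label{lem:tate}
Let $-n\leq j\leq n+1$. A class in $H^1(\Q,\F(j))$ that is unramified away from $p$ and trivial on $D_p$ is zero.
\end{lemma}

\begin{proof}
Restriction to $\Q(\mu_p)$ is injective. It turns the class into a homomorphism on the $\omega^j$-part of the class group, which is zero by (H2).
\end{proof}

\section{Galois arguments}\label{sec:galois}

Suppose $\Theta^n\equiv0\pmod{\varpi^e}$ with $e\geq1$. Take $w>2m$ and $\T$ as in Theorem \ref{thm:cong}, and let $I$ be the kernel of $\T\to\cO/\varpi^e$.

\subsection{The representations that occur}
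The kernels of the powers of $\Phi$ filter $\cN_w\otimes K$. The graded pieces embed in the spaces of cusp forms of degree $g$ for $n<g\leq m$. By \eqref{eq:zhark}, each system of eigenvalues $x$ in $\cN_{w,\m}$ has a Galois representation
\begin{equation}\label{eq:Rx}
R_x=R_C\oplus\bigoplus_{i=g+1}^m\big(\varepsilon^{w+h_i}\oplus\varepsilon^{1-w-h_i}\big),
\end{equation}
where $C$ is a cusp form of degree $g\geq n+1$. By Proposition \ref{prop:galois}(4), $R_x$ determines $g$. The Hecke operators are semisimple on cusp forms, so they are semisimple on $\cN_w\otimes K$. Thus $\T$ is a reduced local ring, which we view inside $\prod_xK$.

By Chebotarev's theorem, $R=(R_x)_x$ has trace in $\T$, and
\begin{equation}\label{eq:trace}
\Tr R\equiv\Tr\rho+\sum_{j=-n}^{n+1}\varepsilon^j\pmod I.
\end{equation}
Each $R_x$ is unramified outside $Np$ and has three further properties.
\begin{enumerate}
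\item[(A)] It has no one-dimensional constituent with trivial reduction. Indeed, in \eqref{eq:Rx} we have $i\geq n+2$, so $-n\leq h_i\leq-1$.
\item[(B)] It has a $D_p$-stable subspace $R_x^+$ with residual constituents $\overline\psi_1,\dots,\overline\psi_n,1$. This is Lemma \ref{lem:ord} with $s=n+1$: the $y_i$ are the eigenvalues of the $\cT_i$, and $u_{n+1}/u_n=1$ and $h_{n+1}=0$. By \eqref{eq:trace} and (H4), $R_x/R_x^+$ has no trivial residual constituent.
\item[(C)] For $y$ in an inertia group at $\ell\mid N$, $R_x(y)-1$ is nilpotent of rank at most one.
\end{enumerate}

\subsection{Extensions of the trivial character}
The residual constituents in \eqref{eq:trace} are absolutely irreducible and distinct, and $p>2m$. Index them by the integers $-n\leq j\leq n+1$ and a symbol $*$, and put $\rho_j=\varepsilon^j$ and $\rho_*=\rho$.

By \cite[Theorem 1.4.4, Proposition 1.5.1]{BC}, there is a basis in which $\cA=\T[R(G_\Q)]$ is a generalized matrix algebra. This means that its $(i,k)$ block consists of all matrices with entries in a finite $\T$-module $\cA_{ik}\subset\prod_xK$, where
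\[
\cA_{ii}=\T,\qquad \cA_{ij}\cA_{jk}\subset\cA_{ik},\qquad \cA_{ik}\cA_{ki}\subset I\quad(i\neq k).
\]
Modulo $I$, the $k$-th diagonal block is $\rho_k$ modulo $\varpi^e$. For $k\neq0$ put
\[
Y_k=\cA_{k0}\Big/\Big(I\cA_{k0}+\sum_{i\neq k,0}\cA_{ki}\cA_{i0}\Big).
\]
Let $\cL\subset\prod_xR_x$ be the column of $\cA$ with index $0$. It has a quotient $\cL_k$ that is an extension of $G_\Q$-modules
\[
0\to Y_k\otimes\rho_k\to\cL_k\to\cO/\varpi^e\to0.
\]
Pushing out gives an injection \cite[Theorem 1.5.5]{BC}
\begin{equation}\label{eq:inj}
\Hom_\cO(Y_k,\cO/\varpi^e)\hookrightarrow H^1(\Q,\rho_k\otimes\cO/\varpi^e).
\end{equation}

\begin{lemma}\label{lem:local}
The extension $\cL_k$ splits over inertia at every $\ell\neq p$. It splits over $D_p$ if $k\neq*$. If $k=*$, its class at $p$ comes from $Y_*\otimes T^+$.
\end{lemma}

\begin{proof}
For $\ell\nmid Np$ there is nothing to prove. Let $\ell\mid N$. By (C), inertia acts through a procyclic group. Let $y$ be a generator and put $Z=R(y)-1$. All $2\times2$ minors of $Z$ vanish. By (H3), some entry $Z_{ab}$ of the $(*,*)$ block is a unit of $\T$. So for every row $r$,
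\[
Z_{r0}=Z_{rb}\,z,\qquad z=Z_{ab}^{-1}Z_{a0}\in\cA_{*0}.
\]
If $r$ is the row of a character $j\neq0$, this lies in $\cA_{j*}\cA_{*0}$ and so vanishes in $Y_j$. In the rows of $*$, it says that the value of the cocycle at $y$ is $\rho(y)-1$ applied to $z$ times the $b$-th basis vector. In both cases the cocycle is a coboundary on inertia.

At $p$, put $\cL^+=\cL\cap\prod_xR_x^+$. By (B), $\cL/\cL^+$ has no trivial Jordan--H\"older factor as a $D_p$-module. So $\cL^+$ surjects onto the quotient $\cO/\varpi^e$ of $\cL_k$. Choose $v\in\cL^+$ mapping to $1$. The cocycle $y\mapsto yv-v$ of $D_p$ takes values in a submodule of $Y_k\otimes\rho_k$ whose Jordan--H\"older factors are among $\overline\psi_1,\dots,\overline\psi_n,1$. By (H4), this submodule is zero if $k\neq*$, and lies in $Y_*\otimes T^+$ if $k=*$.
\end{proof}

\begin{lemma}\label{lem:length}
The module $Y_*$ has length at least $e$.
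\end{lemma}

\begin{proof}
Let $j\neq0$ be the index of a character. By \eqref{eq:inj}, a non-zero map $Y_j\to\F$ would give a non-zero class in $H^1(\Q,\F(j))$, contradicting Lemmas \ref{lem:local} and \ref{lem:tate}. So $Y_j=0$, and Nakayama's lemma gives
\[
\cA_{j0}=\sum_{i\neq j,0}\cA_{ji}\cA_{i0}.
\]
Substitute this identity into itself $s$ times. Each resulting term either lies in $\cA_{j*}\cA_{*0}$, or is a product $\cA_{ji_1}\cA_{i_1i_2}\cdots\cA_{i_s0}$ in which all indices are characters and consecutive indices differ. For large $s$ some index repeats, and then the product lies in $I\cA_{j0}$. Applying Nakayama's lemma again,
\begin{equation}\label{eq:factor}
\cA_{j0}=\cA_{j*}\cA_{*0}.
\end{equation}
It follows that $\cA_{*j}\cA_{j0}\subset I\cA_{*0}$, so $Y_*=\cA_{*0}/I\cA_{*0}$.

Suppose $\cA_{*0}$ had zero image in the factor of $\prod_xK$ indexed by $x$. By \eqref{eq:factor}, so would $\cA_{k0}$ for every $k\neq0$. Then $R_x$ would contain a stable line with trivial reduction, contrary to (A). Hence $\cA_{*0}$ is a faithful $\T$-module, and its Fitting ideal is zero. So the Fitting ideal of $Y_*$ over $\T/I=\cO/\varpi^e$ is zero, which means $\length Y_*\geq e$.
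\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and let $N$ be square-free. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_{2n}$ over $\Q$, of symplectic type and conductor $N$. Suppose that $\pi$ comes from a form $\phi$ on a positive definite even lattice of rank $2n+1$ and determinant $2N$, and that $p$ satisfies \textup{(H1)--(H4)}. Then
\[
\length_\cO H^1_f(\Q,W)\ \geq\ \tfrac12\ord_\varpi\Lalg(\tfrac12,\pi).
\]
In particular:
\begin{enumerate}
\item If $\varpi\mid\Lalg(\frac12,\pi)$, then $H^1_f(\Q,W)\neq0$.
\item If $H^1_f(\Q,W)=0$, then $\Theta^n\not\equiv0\pmod\varpi$ and $\Lalg(\frac12,\pi)$ is a unit.
\item If $L(\frac12,\pi)=0$, then $H^1_f(\Q,W)$ is infinite.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $e\geq1$ be any integer with $\Theta^n\equiv0\pmod{\varpi^e}$. By \eqref{eq:inj} and Lemmas \ref{lem:local} and \ref{lem:selmer}, $\Hom_\cO(Y_*,\cO/\varpi^e)$ injects into $H^1_f(\Q,W)$. It has the same length as $Y_*$, which is at least $e$ by Lemma \ref{lem:length}. Now apply \eqref{eq:content}.
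\end{proof}

\begin{remark}
If $H^1_f(\Q,W)$ is finite, it carries a perfect alternating pairing \cite{Fl}, so its length is even. When $\ord_\varpi\Lalg(\frac12,\pi)=2$, the smallest positive value allowed by \eqref{eq:content}, the inequality therefore holds without the factor $\frac12$.
\end{remark}

\section{Examples}\label{sec:examples}

We make the hypotheses explicit in two cases.

First take $n=2$. Let $F$ be a paramodular newform of square-free level $N>1$ and weight $\det^k\otimes\Sym^j$, with $k\geq3$. Suppose that $F$ is not a lift and has root number $+1$. Its transfer $\pi$ to $\GL_4$ comes from a quinary lattice, with $\lambda=(k+\frac j2-3,\frac j2)$; the correspondence is made explicit in \cite{DPRT}. The theorem concerns the central value of the spinor $L$-function of $F$. Condition (H1) says that $p\nmid\ell(\ell^{2i}-1)$ for $\ell\mid2N$ and $1\leq i\leq5$, and (H2) holds if $p\nmid B_{p-3}$. For such $p$ satisfying (H3) and (H4), the Selmer group is non-zero whenever the weighted representation numbers \eqref{eq:theta} of all binary forms are divisible by $\varpi$.

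Next take $\pi=\Sym^7\Delta$, which is automorphic by \cite{NT}. Here $n=4$, $N=1$ and $\rho=(\Sym^7\rho_\Delta)(-38)$, so $(h_1,\dots,h_4)=(39,28,17,6)$. The root number is $(-1)^{39+28+17+6}=1$. By Remark \ref{rem:exist}, $\pi$ comes from $L=E_8\oplus A_1$, with $\lambda=(35,25,15,5)$.

Let $p\geq79$ be a prime with $p\nmid\tau(p)$. For $i,k\leq4$ and $-4\leq j\leq5$, the integers $h_i+h_k-1$ and $h_i-j$ lie between $1$ and $77$. So (H4) can be read off from inertia. If $p\neq691$, the image of $\overline\rho_\Delta$ contains $\mathrm{SL}_2(\F_p)$ \cite{SD}, which gives (H3). Thus for every prime $p\geq79$ with
\[
p\nmid691\,\tau(p)\,B_{p-3}\,B_{p-5}\prod_{i=1}^9(4^i-1),
\]
divisibility of $\Lalg(\frac12,\Sym^7\Delta)$ by $p$ produces an element of order $p$ in the central Selmer group of this motive of rank eight.

\end{document}
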